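\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\def\ve{\varepsilon}
\def\d{{\rm d}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathbb R}

\begin{document}
\title{Restrictions of Maass forms to almost every curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ghosh, Reznikov and Sarnak proposed sharp bounds for the $L^2$-restriction of Hecke--Maass forms to any fixed analytic arc. We prove their lower bound for almost every arc, for the whole sequence of forms, and with the constant predicted by the random wave model. It follows from a quantum unique ergodic restriction theorem. We also show that on almost every arc all forms of large frequency $t$ change sign at least $t^{1-\ve}$ times, which is the optimal exponent. A uniform lower bound for the restrictions holds on every closed negatively curved surface, and the bound for sign changes holds on every closed surface.
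\end{abstract}
\maketitle

\section{Introduction.}

Let $\mathbb X=\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$, and let $\phi$ run over an orthonormal basis of real Hecke--Maass cusp forms, both even and odd. Thus $\int_{\mathbb X}\phi^2\,\d{\rm A}=1$ and $\Delta\phi+\lambda_\phi\phi=0$, with $\lambda_\phi=\frac14+t_\phi^2$. There are $O(T^2)$ forms with $t_\phi\le T$. Write $Z_\phi$ for the nodal line, ${\rm K}^\beta(\phi)$ for the number of sign changes of $\phi$ along an arc $\beta$, and $\d^\times z$ for arclength.

Ghosh, Reznikov and Sarnak \cite{GRS} study $Z_\phi$ by restricting $\phi$ to curves. For even forms and any fixed analytic arc they proposed that
\begin{equation}\label{conj}
t_\phi^{-\ve}\ll\int_\beta\phi^2\,\d^\times z\ll t_\phi^{\ve}.
\end{equation}
They proved this for closed horocycles and for long pieces of the vertical geodesics fixed by $z\mapsto-\bar z$. On these curves they deduced that ${\rm K}^\beta(\phi)\gg t_\phi^{1/12-\ve}$, assuming the Lindel\"of Hypothesis in the second case. The expected order is $t_\phi$. On the imaginary axis Zenz \cite{Ze}, building on \cite{JJ}, has obtained $t_\phi^{1/6-\ve}$ unconditionally. Ki \cite{Ki} obtains $t_\phi^{1-\ve}$ on certain horizontal and vertical segments which depend on $\phi$.

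On a general curve the Fourier expansion is of little use. The restriction theorems of Toth--Zelditch \cite{TZ13} and Dyatlov--Zworski \cite{DZ} cover such curves, but they discard a set of eigenfunctions of density zero, even when Quantum Unique Ergodicity (QUE) is known. The theorems of \cite{CTZ} and \cite{GZ} keep the whole sequence, but they concern $\phi$ and its normal derivative together, and so allow $\phi$ itself to be small. On the flat torus, Bourgain and Rudnick \cite{BR} proved a uniform lower bound and found $t^{1-\ve}$ zeros for all eigenfunctions on analytic curves of nonzero curvature.

We keep the whole sequence of forms and discard a null set of curves. Let $\Psi$ be a smooth map, with nonvanishing Jacobian, from a neighborhood of $[-2,2]^2$ to $\mathbb H$. Put
\[
\U_D=\{u\in\R[x]:\ \deg u<D,\ |u|<1\text{ on }[-2,2]\},\qquad
\beta_u(x)=\Psi(x,u(x)),\quad |x|\le1 .
\]
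Every regular smooth (or analytic) arc is $\beta_0$ for a suitable smooth (or analytic) $\Psi$. A subarc is the restriction of $\beta_u$ to an interval of positive length.

\begin{thm}\label{T1}
Let $D\ge6$. For Lebesgue almost every $u\in\U_D$ and every subarc $\beta$ of $\beta_u$,
\[
\liminf_{t_\phi\to\infty}\int_\beta\phi^2\,\d^\times z\ \ge\ \frac{{\rm length}(\beta)}{{\rm Area}(\mathbb X)}=\frac3\pi\,{\rm length}(\beta).
\]
\end{thm}

This comes from an exact limit in phase space. Put $h=\lambda_\phi^{-1/2}$, let $v_u(x)$ be the hyperbolic speed of $\beta_u$, and let
\[
B_u=\{(x,\xi):\ |x|<1,\ |\xi|<v_u(x)\}.
\]
The points of $B_u$ correspond to geodesics crossing $\beta_u$ transversally. Let $f_u(x)$ be $\phi(\Psi(x,u(x)))$, cut off smoothly outside $[-\frac32,\frac32]$, and let $\Op$ denote semiclassical quantization on the line.

\begin{thm}\label{T2}
Let $D\ge6$. For almost every $u\in\U_D$ and every $a\in C_c^\infty(B_u)$,
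\[
\lim_{t_\phi\to\infty}\langle\Op(a)f_u,f_u\rangle_{L^2(\R)}
=\frac1{\pi\,{\rm Area}(\mathbb X)}\iint\frac{a(x,\xi)}{\sqrt{v_u(x)^2-\xi^2}}\,\d x\,\d\xi .
\]
\end{thm}

Arithmetic enters these two theorems only through QUE and, for the value $6$, through Ki's bound for the $L^4$-norm. Now let $\mathbb Y$ be any closed connected Riemannian surface, let $\phi$ run over a real orthonormal basis of eigenfunctions, with $t_\phi=\lambda_\phi^{1/2}$, and let $\Psi$ take values in $\mathbb Y$.

\begin{thm}\label{T3}
Let $D\ge10$. For almost every $u\in\U_D$ the following hold.
\begin{itemize}
\item[(1)] The conclusions of Theorems \ref{T1} and \ref{T2}, with ${\rm Area}(\mathbb Y)$ in place of ${\rm Area}(\mathbb X)$, hold along every subsequence which equidistributes in $S^*\mathbb Y$.
\item[(2)] If $\mathbb Y$ is negatively curved, then $\liminf_{t_\phi\to\infty}\int_\beta\phi^2\,\d^\times z>0$ for every subarc $\beta$ of $\beta_u$.
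\end{itemize}
\end{thm}

For sign changes the degree has to grow as $\ve$ decreases, so we pass to power series. Let $\omega_0,\omega_1,\dots$ be independent and uniform in $[-1,1]$, and let $\beta_\omega$ be the arc $\beta_u$ with
\[
u(x)=\sum_{n\ge0}\omega_n8^{-n-1}x^n .
\]
It is analytic if $\Psi$ is. The three theorems above also hold for almost every $\beta_\omega$ (see Section 2).

\begin{thm}\label{T4}
On $\mathbb X$, or on any $\mathbb Y$, for almost every $\omega$, every subarc $\beta$ of $\beta_\omega$ and every $\ve>0$, we have
\[
{\rm K}^\beta(\phi)\ge t_\phi^{1-\ve}
\]
for all but finitely many $\phi$. On $\mathbb X$, if $\Psi$ is analytic, we also have $|Z_\phi\cap\beta|\ll t_\phi$ for large $t_\phi$.
\end{thm}

We obtain the upper bound in \eqref{conj} only after removing a bounded number of short subarcs, which may depend on $\phi$.

\begin{thm}\label{T5}
On $\mathbb X$, the following holds for almost every $\omega$, every $\ve>0$ and every $n$. Divide $[-1,1]$ into $n$ equal intervals. Then for all but finitely many $\phi$, we have $\int_If_u^4\,\d x\le t_\phi^\ve$ for all of these intervals $I$ with at most $6/\ve+2$ exceptions.
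\end{thm}

\begin{rem}
These results fall short of the main problems in \cite{GRS}. They do not prove the full upper bound in \eqref{conj}, and they say nothing about any particular curve. Some curves must be excluded, since the odd forms vanish on the imaginary axis. In particular we obtain no new bound for the number of nodal domains, for which the sign changes have to be found on the fixed set of the reflection.
\end{rem}

The difficulty is that one curve has to serve for all $\phi$. The Borel--Cantelli lemma requires each form to fail with probability $O(t_\phi^{-2-\delta})$, whereas a variance computation gives about $t_\phi^{-1}$. We therefore estimate the probability of failing on $k$ separated subarcs at once. Polynomial interpolation makes these failures behave as if they were independent, and the saving is raised to the $k$-th power (Section 3). In the limit the failure is then confined to $k-1$ points, and a deterministic estimate shows that, under QUE, these points carry no transversal mass (Sections 4 and 5). The use of products over separated pieces is in the spirit of Bourgain and Guth \cite{BG}. The deterministic estimate is a version of the theorem on Cauchy data in \cite{CTZ}, and we include a proof.

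\section{Preliminaries and QUE.}

Multiply $\phi\circ\Psi$ by a fixed smooth cutoff supported in $(-2,2)^2$ and equal to $1$ on $[-\frac32,\frac32]^2$, and call the result $f$. On the smaller square, $h^2\Delta f+f=0$ for the pulled back metric. For any polynomial $u$ we write $f_u(x)=f(x,u(x))$. Interior elliptic estimates on balls of radius $h$ give, for each multi-index $\alpha$,
\begin{equation}\label{ell}
\|(h\partial)^\alpha f\|_\infty\ll h^{-1},\qquad \|(h\partial)^\alpha f\|_2\ll1,\qquad \|(h\partial)^\alpha f\|_4\ll\|\phi\|_4 .
\end{equation}
By Ki \cite[Theorem 1]{Ki} (see also \cite{Zh}) and Sogge \cite{Sog} respectively,
\begin{equation}\label{L4}
\|\phi\|_4^4\ll_\ve t_\phi^\ve\ \text{ on }\mathbb X,\qquad\qquad \|\phi\|_4^4\ll t_\phi^{1/2}\ \text{ on }\mathbb Y .
\end{equation}
In both cases $\sum_\phi h^{2+\delta}<\infty$ for every $\delta>0$, by Weyl's law. (On $\mathbb Y$ we omit the constant eigenfunction.)

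We use the standard semiclassical calculus \cite{Zw}. For $a\in C_c^\infty(\R^2)$,
\begin{equation}\label{op}
\Op(a)w(x)=\int k_a(x,z)\,w(x+hz)\,\d z,\qquad k_a(x,z)=\frac1{2\pi}\int a(x,\xi)e^{-iz\xi}\,\d\xi ,
\end{equation}
and $k_a$ decays rapidly in $z$. We put $Q_a(u)=\langle\Op(a)f_u,f_u\rangle$.

Every sequence of $\phi$'s has a subsequence along which $f$ has a semiclassical measure $\mu$, which we take with respect to the inner product of $L^2(\d x\,\d y)$. Over $(-\frac32,\frac32)^2$ it is carried by the unit covectors, and its product with the area density is invariant under the geodesic flow. We need two facts about it.
\begin{itemize}
\item[(i)] On $\mathbb X$, the microlocal lifts of the $\phi$'s converge to the normalized Liouville measure (Lindenstrauss \cite{Li}, Soundararajan \cite{Sou}). With $\vartheta$ the angle in the unit circle of the fiber, this says
\begin{equation}\label{que}
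\d\mu=\frac1{{\rm Area}(\mathbb X)}\,\d x\,\d y\,\frac{\d\vartheta}{2\pi}.
\end{equation}
\item[(ii)] On a negatively curved $\mathbb Y$, every semiclassical measure has full support in $S^*\mathbb Y$ (Dyatlov--Jin \cite{DJ}, Dyatlov--Jin--Nonnenmacher \cite{DJN}).
\end{itemize}

Throughout, $\chi$ is a fixed even real Schwartz function whose Fourier transform equals $1$ near $0$, and
\[
\rho=h^{49/50},\qquad \ell=h^{48/50},\qquad M=h^{-1/100}.
\]
We shall compare $Q_a(u)$ with its average over a thin strip of parallel arcs,
\[
\overline Q_a(u)=\int Q_a(u+\rho s)\chi(s)\,\d s .
\]

Finally, suppose that for some $D$ a property of arcs holds for every $\Psi$ and almost every $u\in\U_D$. Then it holds for almost every $\beta_\omega$. To see this, fix the $\omega_n$ with $n\ge D$, and let $\tau$ be the corresponding tail of the power series and $p$ the remaining polynomial. Both are at most $\frac16$ in size on $[-2,2]$. Hence $\beta_\omega$ is the arc attached to $2p\in\U_D$ and to the map $\Psi(x,\tau(x)+y/2)$, and Fubini's theorem applies.

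\section{A mean-value theorem.}

Fix $k\ge1$, $D\ge2k$ and pairwise disjoint closed intervals $I_1,\dots,I_k\subset[-1,1]$. Implied constants may depend on these. Let $m_0$ be the supremum of $\max_{[-2,2]}|u'|$ over $u\in\U_D$.

\begin{lem}\label{dens}
For $x_j\in I_j$, the images of Lebesgue measure on $\U_D$ under the maps
\[
u\mapsto(u(x_j))_{j\le k}\qquad\text{and}\qquad u\mapsto(u(x_j),u'(x_j))_{j\le k}
\]
have densities that are bounded uniformly in the $x_j$.
\end{lem}
\begin{proof}
By Hermite interpolation these linear maps have uniformly bounded right inverses, and $\U_D$ is a bounded set.
\end{proof}

Consider a function $G(x,y,m)$ on $I\times\R^2$, measurable in $x$ and smooth in $(y,m)$, together with linear forms $u\mapsto m(x;u)$, measurable in $x$, such that $|m(x;u)|\le\max_{[-2,2]}|u'|$. We say that $G$ is \emph{admissible of size $\Lambda$} if
\begin{equation}\label{adm}
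|\partial_m^nG|\ll_n h^{-2}M^n\quad(n\ge0),\qquad \iint\sup_{|m|\le m_0}|G(x,y,m)|^2\,\d x\,\d y\ll\Lambda .
\end{equation}
Write $G[x]=G(x,u(x),m(x;u))$ and
\[
G^\flat(x,y,m)=\int G(x,y+\rho s,m)\chi(s)\,\d s,\qquad Y(G;u)=\int_I(G-G^\flat)[x]\,\d x .
\]

\begin{prop}\label{mean}
Let $G_j$ be admissible of size $\Lambda$ on $I_j$ for $1\le j\le k$, and let $W\in C_c^\infty(\U_D)$ be nonnegative. Then
\[
\int W(u)\prod_{j=1}^k|Y(G_j;u)|^2\,\d u\ll(\ell\Lambda)^k+h^{10}.
\]
\end{prop}
\begin{proof}
Put $g_j=G_j-G_j^\flat$. The left side is the integral, over $x_j,x_j'\in I_j$, of
\[
J=\int W(u)\prod_{j=1}^k g_j[x_j]\,\overline{g_j[x_j']}\,\d u .
\]

\noindent(i) \underline{Some pair is separated}. Say $|x_1-x_1'|\ge\ell$. For $N\ge2$, the function $\chi_N$ with Fourier transform $(1-\hat\chi(\eta))(i\eta)^{-N}$ is integrable. Let $g$ be the convolution in $y$ of $G_1$ with $\rho^{-1}\chi_N(\cdot/\rho)$. Then $g_1=\rho^N\partial_y^Ng$, and $g$ and all the $g_j$ satisfy the first condition in \eqref{adm}. The polynomial
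\[
p(x)=\frac{x-x_1'}{x_1-x_1'}\prod_{j=2}^k\frac{(x-x_j)(x-x_j')}{(x_1-x_j)(x_1-x_j')}
\]
has degree less than $D$ and coefficients $O(1/\ell)$. It equals $1$ at $x_1$ and vanishes at the other $2k-1$ points. Let $\partial_p$ be the derivative with respect to $u$ in the direction $p$, and put $\gamma=m(x_1;p)\ll1/\ell$. Since $\partial_p(g[x_1])=(\partial_yg+\gamma\,\partial_mg)[x_1]$, we have
\[
g_1[x_1]=\rho^N\sum_{n=0}^N\binom Nn(-\gamma)^{N-n}\,\partial_p^n\big((\partial_m^{N-n}g)[x_1]\big).
\]
Insert this in $J$ and integrate by parts. In each of the other $2k-1$ factors the argument $y$ is constant in the direction $p$, so $\partial_p$ acts on the argument $m$ only and costs $O(M/\ell)$. On $W$ it costs $O(1/\ell)$. Hence
\[
J\ll(\rho M/\ell)^Nh^{-4k}=h^{N/100-4k},
\]
which is $O(h^{10})$ when $N$ is large.

\smallskip\noindent(ii) \underline{All pairs are close}. Now $|x_j-x_j'|<\ell$ for every $j$. Put $g_j^*(x,y)=\sup_{|m|\le m_0}|g_j(x,y,m)|$, so that $\|g_j^*\|_2^2\ll\Lambda$ by Young's inequality. We use
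\[
|g_j[x_j]\,g_j[x_j']|\le g_j^*(x_j,u(x_j))^2+g_j^*(x_j',u(x_j'))^2
\]
and multiply out. By symmetry it is enough to treat the term in which every $x_j$ is chosen. By Lemma \ref{dens} its integral over $u$ is $\ll\prod_j\int g_j^*(x_j,y)^2\,\d y$. Integrating over the $x_j'$ and then over the $x_j$ gives $O((\ell\Lambda)^k)$.
\end{proof}

\section{Restriction to thin strips.}

In this section $u\in\U_D$ is arbitrary and fixed. We replace $y$ by $y-u(x)$. This preserves $\d x\,\d y$ and \eqref{ell}, and turns $\beta_u$ into a piece of the line $y=0$. The eigenvalue equation then holds for $|x|<\frac32$, $|y|<\frac12$. Fix a nonnegative $\chi_0\in C_c^\infty(-1,1)$ with $\int\chi_0=1$ and $\chi_0(0)>0$.

\begin{prop}\label{strip}
Every sequence of $\phi$'s with $t_\phi\to\infty$ has a subsequence along which $\mu$ exists and
\[
Q_a(u)\to\int a\,\d\sigma,\qquad \overline Q_a(u)\to\int a\,\d\nu\qquad\text{for all }a\in C_c^\infty(B_u).
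\]
Here $\sigma$ and $\nu$ are Radon measures on $B_u$ with $0\le\sigma\le2\nu$, and
\begin{equation}\label{nu}
\int a\,\d\nu=\lim_{r\to0}\frac1r\int a(x,\xi)\chi_0(y/r)\,\d\mu .
\end{equation}
Moreover, along this subsequence, for real $\psi\in C_c^\infty(-1,1)$,
\begin{equation}\label{low}
\liminf\int\psi^2f_u^2\,\d x\ge\int\psi(x)^2\,\d\sigma .
\end{equation}
\end{prop}

\begin{proof}
We separate the waves crossing the arc in the two directions. Write $D_y=-i\partial_y$ and $f(y)=f(\cdot,y)$. After division by a positive function the equation reads
\[
\big((hD_y)^2+P_1\,hD_y+P_2\big)f=0,
\]
where $P_i$ is a semiclassical differential operator of order $i$ in $x$, depending on $y$. At $y=0$ the least norm of a covector $(\xi,\eta)$ with given $\xi$ is $|\xi|/v_u(x)$. So over $B_u$ the principal symbol has two distinct real roots $\eta=\eta_\pm(x,y,\xi)$.

Given a compact set $\mathcal K\subset B_u$, take $c\in C_c^\infty(B_u)$ equal to $1$ near $\mathcal K$. Take $y_0>0$ so that the roots remain real and distinct near the support of $c$ for $|y|\le y_0$. Away from that support we cut the roots off to compactly supported real symbols. Put $c_\pm=c/(\eta_\pm-\eta_\mp)$ and
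\[
F_\pm(y)=\Op(c_\pm)\,hD_yf(y)-\Op(c_\pm\eta_\mp)f(y),\qquad\text{so that}\qquad F_++F_-=\Op(c)f .
\]
Let $N(y)=1+\|f(y)\|+\|hD_yf(y)\|$, the norms being in $L^2(\d x)$. By \eqref{ell}, $\int_{-y_0}^{y_0}N^2\,\d y\ll1$.

On the support of $c$, the principal symbols of $P_1$ and $P_2$ are $-\eta_+-\eta_-$ and $\eta_+\eta_-$. The region $|x|\ge\frac32$ contributes $O(h^\infty)$ by \eqref{ell} and \eqref{op}. The equation and the composition formula therefore give
\begin{equation}\label{ode}
\partial_yF_\pm=\frac ih\Op(\eta_\pm)F_\pm+O_{L^2}(N(y)).
\end{equation}
Now $\Op(\eta_\pm)$ is self-adjoint up to $O(h)$, and $\|F_\pm\|\ll N$. Thus $\frac{\d}{\d y}\|F_\pm\|^2\ll N^2$, and since $\int\|F_\pm\|^2\,\d y\ll1$ we get
\begin{equation}\label{bdd}
\|F_\pm(y)\|\ll1\qquad(|y|\le y_0).
\end{equation}
By \eqref{ode} and \eqref{bdd}, for any smooth symbol $b(x,y,\xi)$ with compact support in $(x,\xi)$ and any signs $e,e'$,
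\begin{equation}\label{der}
\frac{\d}{\d y}\langle\Op(b)F_e,F_{e'}\rangle=\frac ih\big\langle\Op\big(b(\eta_e-\eta_{e'})\big)F_e,F_{e'}\big\rangle+O(N(y)).
\end{equation}

Let $a$ be supported in $\mathcal K$, and put $q(y)=\sum_\pm\langle\Op(a)F_\pm,F_\pm\rangle$. Up to $O(h^\infty)$, $Q_a(u+y)$ equals $\langle\Op(a)(F_++F_-),F_++F_-\rangle$. We apply \eqref{der} with $b=a$ to the two diagonal terms, and with $b=a/(\eta_e-\eta_{e'})$ to the other two. This gives $q'\ll N$, and hence
\[
Q_a(u+y)=q(0)+O(|y|^{1/2})+hR'(y)+O(hN(y))\qquad(|y|\le y_0),
\]
for some function $R\ll1$. Average this at the scale $\rho$, integrating $R'$ by parts. The range $|y|>y_0$ is negligible and $h/\rho\to0$, so
\[
\overline Q_a(u)=q(0)+o(1).
\]
Averaging instead at a fixed scale $r<y_0$ gives
\[
\frac1r\int Q_a(u+y)\chi_0(y/r)\,\d y=q(0)+O(r^{1/2})+o(1).
\]
Pass to a subsequence along which $\mu$ exists. The left side then tends to $r^{-1}\int a\chi_0(y/r)\,\d\mu$; the symbol need not have compact support in $\eta$, because $\|hD_yf\|_2\ll1$. Letting $r\to0$ shows that the limit in \eqref{nu} exists, and that both $q(0)$ and $\overline Q_a(u)$ converge to it.

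By \eqref{bdd}, $\Op(c)f_u$ is bounded in $L^2$. Exhausting $B_u$ by compact sets, we find a further subsequence along which $f_u$ has a semiclassical measure $\sigma\ge0$ on $B_u$. If $a=b^2$ with $b$ real, then at $y=0$
\[
Q_a(u)=\|\Op(b)(F_++F_-)\|^2+o(1)\le2q(0)+o(1),
\]
so $\sigma\le2\nu$. Finally let $b\in C_c^\infty(B_u)$ with $0\le b\le1$. Then $\|\Op(b)\|\le1+o(1)$ and $\|\Op(b)\psi f_u\|^2\to\int b^2\psi^2\,\d\sigma$. Letting $b$ increase to $1$ gives \eqref{low}.
\end{proof}

\section{Restriction to almost every arc.}

\subsection{The two measures agree.}
Take $k=3$ on $\mathbb X$ and $k=5$ on $\mathbb Y$, and let $D\ge2k$.

\begin{prop}\label{agree}
For almost every $u\in\U_D$, and for every subsequence as in Proposition \ref{strip}, the measure $\sigma-\nu$ is supported on at most $k-1$ lines $x={\rm const}$.
\end{prop}
\begin{proof}
Let $a\in C_c^\infty(\R^2)$ be supported in $I\times\R$. For $z\neq0$ put
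\[
G_z(x,y,m)=(1+z^2)\,k_a(x,z)\,f(x,y)\,f(x+hz,y+hzm),\qquad m(x;u)=\frac{u(x+hz)-u(x)}{hz}.
\]
When $|x+hz|>2$ we have $G_z=0$, and we take $m(x;u)=0$ instead. Adding a constant to $u$ does not change $m(x;u)$, so by \eqref{op}
\begin{equation}\label{diff}
Q_a(u)-\overline Q_a(u)=\int Y(G_z;u)\,\frac{\d z}{1+z^2}.
\end{equation}

We claim that $G_z$ is admissible of size $\|\phi\|_4^4$, uniformly in $z$. The first condition in \eqref{adm} follows from \eqref{ell} and the decay of $k_a$. For the second, Sobolev's inequality in one variable gives
\[
\sup_{|m|\le m_0}|f(x+hz,y+hzm)|^4\ll\int_{|s|\le m_0|z|+1}\big(|f|^4+|h\partial_yf|^4\big)(x+hz,y+hs)\,\d s .
\]
The integral of this over $(x,y)$ is $O((1+|z|)\|\phi\|_4^4)$. The claim follows by the Cauchy--Schwarz inequality and the decay of $k_a$.

Now let $a_1,\dots,a_k$ be supported over pairwise disjoint closed subintervals of $[-1,1]$. Applying Cauchy--Schwarz to \eqref{diff} and then Proposition \ref{mean}, we get
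\[
\int W(u)\prod_{j=1}^k|Q_{a_j}(u)-\overline Q_{a_j}(u)|^2\,\d u\ll\big(\ell\,\|\phi\|_4^4\big)^k+h^{10}\ll h^{2.3},
\]
by \eqref{L4} and our choice of $k$. This is summable over $\phi$. Since $W$ is arbitrary, for almost every $u$
\begin{equation}\label{prod}
\prod_{j=1}^k\big(Q_{a_j}(u)-\overline Q_{a_j}(u)\big)\to0\qquad(t_\phi\to\infty).
\end{equation}
Let $\mathcal A$ be the set of rational translates and dilates of one nonnegative bump function on $\R^2$. It is countable, so outside a single null set \eqref{prod} holds for all such $k$-tuples from $\mathcal A$.

Take $u$ outside this set. Suppose the support of $\sigma-\nu$ contains $k$ points with distinct $x$-coordinates. In an arbitrarily small neighborhood of the $j$-th point, contained in $B_u$, we can find $a_j\in\mathcal A$ with $\int a_j\,\d(\sigma-\nu)\ne0$. The product in \eqref{prod} then has a nonzero limit along the subsequence, a contradiction.
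\end{proof}

\subsection{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}.}
Let $u$ be as in Proposition \ref{agree}. From any sequence of forms on $\mathbb X$, extract a subsequence as in Proposition \ref{strip}. A unit covector at angle $\vartheta$ to the arc has $\xi=v_u(x)\cos\vartheta$. So \eqref{que} and \eqref{nu} give
\[
\d\nu=\frac1{\pi\,{\rm Area}(\mathbb X)}\,\frac{\d x\,\d\xi}{\sqrt{v_u(x)^2-\xi^2}} .
\]
This measure gives no mass to a line $x={\rm const}$, and neither does $\sigma$, since $\sigma\le2\nu$. Hence $\sigma=\nu$. As the limit does not depend on the subsequence, Theorem \ref{T2} follows.

The $x$-marginal of $\nu$ is $\d x/{\rm Area}(\mathbb X)$. Let $\beta$ correspond to the interval $I$, and let $\psi^2$ increase to $v_u$ on the interior of $I$. Then \eqref{low} gives Theorem \ref{T1}. The same argument proves Theorem \ref{T3}(1).

For Theorem \ref{T3}(2), suppose that $\int_If_u^2\,\d x\to0$ along some sequence, and extract a subsequence as before. By \eqref{low}, $\sigma$ vanishes over the interior of $I$. By Proposition \ref{agree}, $\nu$ vanishes over some open interval $I'\subset I$. Let $\Sigma$ be a small open set of unit covectors over $I'\times\{0\}$, close to a conormal direction. Consider the set swept out by $\Sigma$ under the geodesic flow in times $|s|\le s_0$, with $s_0$ small. Its measure for the invariant limit measure is proportional to $s_0$, and is not zero by full support. Thus its $\mu$-measure is $\gg s_0$. Taking $s_0$ to be a small multiple of $r$ in \eqref{nu}, we find that $\nu$ has positive mass over $I'$. This is a contradiction. \qed

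\subsection{Proof of Theorem \ref{T5}.}
Let $k=\lfloor3/\ve\rfloor+1$ and $D=2k$. For pairwise disjoint closed intervals $I_1,\dots,I_k$, Lemma \ref{dens} and \eqref{L4} give
\[
\int_{\U_D}\prod_{j=1}^k\Big(\int_{I_j}f_u^4\,\d x\Big)\,\d u\ll\|\phi\|_4^{4k}\ll t_\phi^{1/2}.
\]
So the set of $u$ for which all $k$ factors exceed $t_\phi^\ve$ has measure $O(t_\phi^{-5/2})$, which is summable over $\phi$. Among any $2k$ intervals of the partition, $k$ are pairwise disjoint. The theorem follows from the Borel--Cantelli lemma and the last paragraph of Section 2. \qed

\section{Crossings of the nodal line.}

In this section we prove Theorem \ref{T4}. We use the original coordinates $(x,y)$, and $Z$ denotes the zero set of $f$ in $[-\frac32,\frac32]^2$.

\subsection{Short pieces of the nodal line.}
The following is classical (see \cite{Br}).

\begin{lem}\label{pieces}
There are constants $C_0>1>c_0>0$ such that, for small $h$, every square of side $C_0h$ in $[-\frac54,\frac54]^2$ contains a point $A\in Z$. This point lies in a connected subset of $Z\cap\{|\cdot-A|\le c_0h\}$ which contains a point $B$ with $|B-A|=c_0h$.
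\end{lem}
\begin{proof}
For $C_0$ large, the first Dirichlet eigenvalue of the square is less than $h^{-2}$, so $f$ has a zero $A$ in it. For $c_0$ small, the first Dirichlet eigenvalue of the disc of radius $c_0h$ about $A$ exceeds $h^{-2}$, so the maximum principle holds there. If the component of $A$ in $Z$ did not reach the boundary of the disc, some Jordan curve in the disc would surround $A$ and avoid $Z$. Then $f$ would have one strict sign on this curve, and hence inside it. But $f(A)=0$.
\end{proof}

Cover $[-1,1]^2$ by a grid of squares $S$ of side $w=10C_0h$. Apply the lemma to the central square of side $C_0h$ in each $S$. We get points $A_S=(a_S,b_S)$ and
\[
B_S=A_S+c_0h(\cos\vartheta_S,\sin\vartheta_S),
\]
joined by a connected subset $Z_S$ of $Z$ in the interior of $S$. Put
\[
e_S(x,y,m)=b_S-y-m(a_S-x),\qquad d_S(m)=\sin\vartheta_S-m\cos\vartheta_S .
\]
The heights of $A_S$ and $B_S$ above the line of slope $m$ through $(x,y)$ are $e_S$ and $e_S+c_0h\,d_S$.

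\subsection{A smooth count.}
Fix $0<\eta\le\frac1{100}$, and put
\[
\alpha=h^\eta,\qquad \delta=c_0h\alpha,\qquad k=\lfloor3/\eta\rfloor+1,\qquad D=2k .
\]
Choose smooth functions $\theta,\kappa$ with values in $[0,1]$, where $\theta\not\equiv0$ is supported in $(\frac13,\frac23)$, and $\kappa=0$ on $(-\infty,1]$, $\kappa=1$ on $[2,\infty)$. Let $\mathbf 1_S(x)$ be the indicator function of the projection of $S$ to the $x$-axis, and define
\[
G(x,y,m)=\sum_S\mathbf 1_S(x)\sum_\pm\kappa\Big(\pm\frac{d_S(m)}\alpha\Big)\,\theta\Big(\mp\frac{e_S(x,y,m)}\delta\Big),\qquad m(x;u)=u'(x).
\]
Suppose the term of $S$ contributes to $G[x]$. Then $A_S$ and $B_S$ lie on opposite sides of the tangent to the graph of $u$ at $x$, each at vertical distance at least $\delta/3$. Over the projection of $S$, the graph is within $O(h^2)=o(\delta)$ of this tangent. So the graph separates $A_S$ from $B_S$, and therefore meets $Z_S$. It follows that if $I$ is a closed interval in the interior of $I_0\subset[-1,1]$, then for small $h$
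\begin{equation}\label{count}
\#\{x\in I_0:\ f_u(x)=0\}\ge\frac1w\int_IG[x]\,\d x .
\end{equation}

We compare $G$ with a version which is spread over whole squares. Let $\theta_1\in C_c^\infty(\R)$ be nonnegative, positive on $[-1,1]$, and such that $\int\theta_1=\int\theta$. Put $w_1=(1+m_0)w$, and define $G^+$ in the same way as $G$, with $(\delta/w_1)\theta_1(e_S/w_1)$ in place of $\theta(\mp e_S/\delta)$. If $(x,y)\in S$ and $|m|\le m_0$, then $|e_S|\le w_1$. So $G^+\ge0$, and
\begin{equation}\label{plus}
G^+[x]\gg\alpha\qquad\text{if }(x,u(x))\in S\text{ and }|d_S(u'(x))|\ge2\alpha .
\end{equation}

The function $H=G-G^+$ is admissible of size $1$. Indeed, each derivative in $m$ costs $O(1/\alpha)=O(M)$, each $x$ involves $O(1/h)$ squares, and for $|m|\le m_0$ only $O(1)$ terms are nonzero at any point.

For $|m|\le m_0$, the term of $S$ in $H$, as a function of $y$, has integral zero, has $L^1$-norm $O(\delta)$, and is supported within $O(h)$ of $b_S$. Its contribution to $H^\flat$ is therefore $O\big(\delta h\rho^{-2}(1+|y-b_S|/\rho)^{-2}\big)$. Summing over a column of squares gives $H^\flat\ll\delta/\rho=o(\alpha)$. Hence
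\begin{equation}\label{comp}
\int_IG[x]\,\d x=\int_IG^+[x]\,\d x+Y(H|_I;u)+o(\alpha).
\end{equation}

\subsection{Completion of the proof.}
Fix an interval $I_0$ with rational endpoints, and $k+2$ pairwise disjoint closed intervals $I_j$ of positive length in its interior. Put $Y_j=Y(H|_{I_j};u)$. For any three of the intervals, Proposition \ref{mean} gives
\[
\int W(u)\prod\big(\alpha^{-2}|Y_j|\big)^2\,\d u\ll\alpha^{-12}(\ell^3+h^{10})\ll h^{2.7},
\]
which is summable over $\phi$. So for almost every $u$ and all but finitely many $\phi$, at most two of the intervals have $|Y_j|>\alpha^2$.

Next let $E_j(u)$ be the measure of the set of $x\in I_j$ for which $|d_S(u'(x))|<2\alpha$, where $S$ is the square containing $(x,u(x))$. For each $S$, the set of $|m|\le m_0$ with $|d_S(m)|<2\alpha$ has measure $O(\alpha)$, because it is empty unless $|\cos\vartheta_S|\gg1$. By Lemma \ref{dens}, for any $k$ of the intervals
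\[
\int_{\U_D}\prod E_j(u)\,\d u\ll\alpha^k\le h^3 .
\]
This too is summable. So for almost every $u$ and all but finitely many $\phi$, at most $k-1$ of the intervals have $E_j(u)>\frac12|I_j|$.

At least one of the $k+2$ intervals escapes both exceptions. On it, \eqref{count}, \eqref{plus} and \eqref{comp} show that $f_u$ has $\gg\alpha/h\gg t_\phi^{1-\eta}$ zeros in $I_0$.

For almost every $u$ these zeros are sign changes. The singular points of $Z$ are isolated \cite{Ch}, and the rest of $Z$ is a smooth curve. Apply Sard's theorem to $y-u(x)$ on this curve. It shows that for almost every value of the constant term of $u$, the graph avoids the singular points and meets $Z$ transversally. There are only countably many $\phi$, so this holds for all of them at once.

We now pass to $\beta_\omega$ as in Section 2, and let $\eta\to0$ through a sequence. Every subarc contains one with rational endpoints, so the lower bound in Theorem \ref{T4} follows.

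The upper bound is the complexification argument of Toth and Zelditch \cite{TZ09}, as used in \cite{GRS}. For analytic $\Psi$, the function $\phi\circ\beta_\omega$ extends holomorphically to a fixed neighborhood of $[-1,1]$, where it is $O(e^{Ct_\phi})$. By Theorem \ref{T1} its maximum modulus on $[-1,1]$ is $\gg1$. Jensen's formula then gives $O(t_\phi)$ zeros. \qed

\begin{thebibliography}{DJN22}
\bibitem[BG11]{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem[BR12]{BR} J. Bourgain and Z. Rudnick, \emph{Restriction of toral eigenfunctions to hypersurfaces and nodal sets}, Geom. Funct. Anal. 22 (2012).
\bibitem[Br78]{Br} J. Br\"uning, \emph{\"Uber Knoten von Eigenfunktionen des Laplace--Beltrami-Operators}, Math. Z. 158 (1978).
\bibitem[Ch76]{Ch} S.-Y. Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. 51 (1976).
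\bibitem[CTZ13]{CTZ} H. Christianson, J. Toth and S. Zelditch, \emph{Quantum ergodic restriction for Cauchy data: interior QUE and restricted QUE}, Math. Res. Lett. 20 (2013).
\bibitem[DJ18]{DJ} S. Dyatlov and L. Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. 220 (2018).
\bibitem[DJN22]{DJN} S. Dyatlov, L. Jin and S. Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. 35 (2022).
\bibitem[DZ13]{DZ} S. Dyatlov and M. Zworski, \emph{Quantum ergodicity for restrictions to hypersurfaces}, Nonlinearity 26 (2013).
\bibitem[GZ21]{GZ} J. Galkowski and S. Zelditch, \emph{Lower bounds for Cauchy data on curves in a negatively curved surface}, Israel J. Math. 244 (2021).
\bibitem[GRS13]{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013), 1515--1568.
\bibitem[JJ18]{JJ} S. Jang and J. Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. 31 (2018).
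\bibitem[Ki23]{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, arXiv:2302.02625.
\bibitem[Li06]{Li} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).
\bibitem[Sog88]{Sog} C. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. 77 (1988).
\bibitem[Sou10]{Sou} K. Soundararajan, \emph{Quantum unique ergodicity for $\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$}, Ann. of Math. 172 (2010).
\bibitem[TZ09]{TZ09} J. Toth and S. Zelditch, \emph{Counting nodal lines which touch the boundary of an analytic domain}, J. Differential Geom. 81 (2009).
\bibitem[TZ13]{TZ13} J. Toth and S. Zelditch, \emph{Quantum ergodic restriction theorems: manifolds without boundary}, Geom. Funct. Anal. 23 (2013).
\bibitem[Ze26]{Ze} P. Zenz, \emph{Quantitative nodal domain count for Maass forms}, arXiv:2610.31857.
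\bibitem[Zh26]{Zh} T. Zhu, \emph{The random wave conjecture for the fourth moment of Hecke--Maass forms}, arXiv:2612.39693.
\bibitem[Zw12]{Zw} M. Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
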